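\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.72,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\Q}{\mathbb Q}
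\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
\newcommand{\Gm}{\widehat{\mathbf G}_{\mathrm m}}
\newcommand{\kc}{k^\circ}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}
\title{Bend-and-break in $p$-adic K\"ahler geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mori's bend-and-break theorem is the starting point of the minimal model program.
It produces rational curves wherever the canonical class of a projective manifold is negative.
We establish it for smooth proper $p$-adic analytic spaces which are K\"ahler but not necessarily algebraic.
The dimension and the reduction type are arbitrary, the degree bound is optimal, and negativity may be tested against K\"ahler classes instead of curves.
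We deduce a criterion for uniruledness and a numerical cone theorem.
First, we construct covers of curves modulo an arbitrary power of $p$ which replace the Frobenius morphism.
Second, we turn them into analytic maps from curves with holes, which we deform by a maximum principle.
Finally, we recover rational curves from the resulting bubbles by non-archimedean Gromov compactness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Rational curves govern the classification of algebraic varieties, and they are the first objects counted in enumerative geometry.
A compactness theorem controls families of such curves, but it does not say when one exists.
In projective geometry, Shigefumi Mori found the basic reason for their existence: the negativity of the canonical class.

\begin{thm}[Projective bend-and-break \cite{Mori79,MM,JLR}]\label{thm:projective}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field, $H$ an ample divisor, and $C\subset X$ an irreducible curve with $K_X\cdot C<0$.
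Every point of $C$ lies on a rational curve $R$ with $H\cdot R\le (n+1)(H\cdot C)/(-K_X\cdot C)$.
\end{thm}

Mori's proof reduces $X$ modulo infinitely many primes, so it does not apply to non-algebraic manifolds.
The complex K\"ahler case was settled only recently, by analytic methods.

\begin{thm}[Rational curves on complex K\"ahler manifolds \cite{CH,HP,Ou}]\label{thm:complex}
Let $X$ be a compact K\"ahler manifold.
If $K_X$ is not nef, there is a rational curve $R$ with $K_X\cdot R<0$.
If $K_X$ is not pseudo-effective, $X$ is uniruled.
\end{thm}

Following Kontsevich and Tschinkel \cite{KT}, Tony Yue Yu \cite{Yu} defined K\"ahler structures on non-archimedean analytic spaces and proved that stable maps of bounded degree into such a space form a compact moduli stack.
The present paper supplies the corresponding existence theorem over $p$-adic fields.
Here there is no Frobenius morphism, no other prime to reduce at, and no complex analysis.

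Fix a complete discrete valuation field $k$ of characteristic zero, whose residue field $\tilde k$ is algebraically closed of characteristic $p>0$.
We call a proper $k$-analytic space \emph{K\"ahler} if it has a formal model with projective special fiber.\footnote{When $\tilde k=\overline{\mathbb F}_p$, this includes all proper spaces with a K\"ahler structure in the sense of \cite{Yu}; see Lemma \ref{lem:Yu}. We impose no condition on the singularities of the model.}
Ample classes on such special fibers are called \emph{K\"ahler classes}.
They need not come from line bundles on the generic fiber, which may contain no curves at all.
We therefore test positivity against classes
\[\gamma=\nu_*(\omega_1\cdots\omega_m),\]
where $\nu\colon Z\to X$ is a morphism from a geometrically integral K\"ahler space of dimension $m+1$, and the $\omega_i$ are K\"ahler classes on $Z$.
We call these \emph{test classes}.
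Examples are the class of a curve ($m=0$), and $\omega^m\cdot Z$ for a subvariety $Z\subset X$ and a K\"ahler class $\omega$ on $X$.

In the following statements, $X$ is a connected smooth K\"ahler $k$-analytic space of dimension $n$, and $\omega$ is a K\"ahler class on $X$.
Points and rational curves are taken over finite extensions of $k$.

\begin{thm}[$p$-adic bend-and-break]\label{thm:A}
Let $\gamma=\nu_*(\omega_1\cdots\omega_m)$ be a test class with $K_X\cdot\gamma<0$.
Every point of $\nu(Z)$ lies on a rational curve $R$ in $X$ such that
\[\omega\cdot R\le (n+1)\,\frac{\omega\cdot\gamma}{-K_X\cdot\gamma}.\]
In particular, if $K_X\cdot\omega_1\cdots\omega_{n-1}<0$ for some K\"ahler classes on $X$, or on a modification of $X$, then $X$ is covered by rational curves.
\end{thm}

The constant $n+1$ is attained by projective space.
Let us call a class \emph{nef} if it is non-negative on all test classes.
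On a complex K\"ahler manifold this is equivalent to the usual definition, by \cite{DP}.
In the $p$-adic setting we take it as the definition; we do not prove that nef classes are limits of K\"ahler classes.

\begin{thm}[$p$-adic cone theorem, numerical form]\label{thm:B}
For every test class $\gamma$ with $K_X\cdot\gamma<0$, there is a rational curve $R$ in $X$ such that
\[0<-K_X\cdot R\le n+1,\qquad \frac{\omega\cdot R}{-K_X\cdot R}\le\frac{\omega\cdot\gamma}{-K_X\cdot\gamma}.\]
Consequently, if $K_X$ is not nef, then the least $t$ for which $K_X+t\omega$ is nef is rational, and $K_X+t\omega$ vanishes on a rational curve $R$ with $0<-K_X\cdot R\le n+1$.
\end{thm}

\begin{rem}
The K\"ahler hypothesis is necessary.
Let $A$ be a line bundle of degree greater than $2g-2$ on a curve $C$ of genus $g\ge1$.
Let $X$ be the quotient by $p^{\mathbb Z}$ of the complement of the zero section in $\cO_C\oplus A$.
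This is a smooth proper bundle of Hopf surfaces over $C$, so it contains no rational curve.
Yet $K_X$ is negative on the section $(1,0)$.
\end{rem}

Two further results carry most of the proof.
Mori needs covers of a curve whose degree is much larger than their genus.
The Riemann--Hurwitz formula forbids them in characteristic zero, but they exist to any finite $p$-adic precision.

\begin{thm}[Approximate Frobenius covers (Theorem \ref{thm:Frobenius})]
Let $\fC$ be a normal flat projective curve over $\kc$ with reduced special fiber, and let $r,\epsilon>0$.
After a finite extension of $k$, there is another such curve, of genus at most $\epsilon N$, which modulo $p^r$ is a cover of $\fC$ of degree $N$.
\end{thm}

The defect of an approximate map to $X$ can be pushed into small holes in the source.
Maps with holes do not have a proper moduli space, but they can still be bent.

\begin{thm}[Bending maps with holes (Theorem \ref{thm:bend})]
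Let $f$ be a map to $X$ from a curve of genus $g$ with $h$ sufficiently deep holes.
If $-K_X\cdot[f]+n(1-g)\ge(n+1)h$, then $f$ can be deformed so that area moves a prescribed distance towards all the holes attached to one vertex of the curve.
\end{thm}

\medskip
\paragraph{\textbf{Outline of the paper}}
Section \ref{sec:settings} fixes notation and states Gromov compactness in the form we need.
Section \ref{sec:Frobenius} constructs approximate complete intersections and approximate Frobenius covers.
Section \ref{sec:holes} turns them into maps with holes.
Section \ref{sec:bend} bends these maps.
Section \ref{sec:break} breaks off the bubbles and proves Theorems \ref{thm:A} and \ref{thm:B}.

\medskip
\paragraph{\textbf{Related works}}
The overall plan is that of Mori \cite{Mori79,Mori82}.
Fixing many points to bound the degree is due to Miyaoka and Mori \cite{MM}.
Jovinelly, Lehmann and Riedl \cite{JLR} reached the constant $n+1$ by breaking at many marked points at once.
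Recently, rational curves have been constructed without positive characteristic, using jets on projective varieties \cite{Jets} and holomorphic discs in complex K\"ahler manifolds \cite{LSWZ}.
We know of no earlier result of this kind for non-algebraic $p$-adic spaces.

Projective reduction was proposed as a K\"ahler condition by Li \cite{Li} and Hansen--Li \cite{HL}.
Petrov \cite{Pet} showed that it does not imply Hodge symmetry, so these spaces are not complex K\"ahler manifolds in disguise.

Our Newton iteration is that of Elkik \cite{Elk}.
The reglued target in Section \ref{sec:bend} plays the role of Gromov's inhomogeneous Cauchy--Riemann equation \cite{Gro}.
Lemma \ref{lem:polynomial} is elementary, but it is in the spirit of Scholze's approximation lemma \cite{Sch}.

\section{Basic settings of \texorpdfstring{$p$}{p}-adic K\"ahler geometry}\label{sec:settings}

We normalize $\val(p)=1$.
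We replace $k$ by finite extensions without further notice; this does not change special fibers.
All precisions and lengths are positive rational numbers, which we may thus assume to lie in $\val(k^\times)$.
Constants said to depend only on given data are independent of these extensions.

A \emph{model} is a flat formal scheme $\fX$ of finite type over $\kc$, with generic fiber $\fX_\eta$ and special fiber $\fX_s$.
We denote by $\fX_{(r)}$ its reduction modulo an element of valuation $r$, and ``modulo $r$'' refers to this reduction.
For every line bundle on $\fX_s$, some power extends to $\fX_{(r)}$, because the successive obstruction groups are killed by $p$.
We use \cite{BL} for models, \cite{Con} for irreducible components and normalization, and \cite{BPR} for semistable models and skeleta of curves.

Let $X$ be a proper $k$-analytic space.
A \emph{class} on $X$ is an element of $\varinjlim_\fX\operatorname{Pic}(\fX_s)\otimes\Q$, taken modulo the classes of vertical Cartier divisors, i.e.\ those supported on the special fiber.
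Every line bundle on $X$ defines a class.
A class is \emph{K\"ahler} if it has an ample representative on some model.
It then has one on every admissible blow-up of this model, by subtracting a small multiple of the exceptional divisor.

For a test class $\gamma$, choose a model $\fZ$ of $Z$ such that $\nu$ extends to $\fZ\to\fX$ and each $\omega_i$ has an ample representative $L_i$.
For a line bundle $A$ on $\fX_s$, put
\[A\cdot\gamma=\big(\nu^*A\cdot L_1\cdots L_m\cdot[\fZ_s]\big).\]
This does not depend on the choices, by the projection formula and because vertical Cartier divisors intersect $[\fZ_s]$ trivially.
By the reduced fiber theorem \cite{BLR}, we may and do assume that $\fZ_s$ is reduced.

\begin{lem}\label{lem:Yu}
Assume $\tilde k=\overline{\mathbb F}_p$.
If a proper space has a K\"ahler structure with respect to an SNC model $\fX$ in the sense of \cite{Yu}, then $\fX_s$ is projective.
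\end{lem}
\begin{proof}
The curvature of the K\"ahler structure consists of ample real numerical classes on the components of $\fX_s^{\mathrm{red}}$, which agree on double intersections \cite[\S3]{Yu}.
These conditions are rational and linear, so there are ample line bundles with the same property.
Over $\overline{\mathbb F}_p$, numerically trivial line bundles and non-zero constants are torsion.
So suitable powers of our bundles are isomorphic on double intersections, compatibly on triple intersections.
They glue to an ample bundle on $\fX_s^{\mathrm{red}}$, a power of which extends to $\fX_s$.
\end{proof}

From now on, $X$ and $\omega$ are as in the introduction.
After scaling $\omega$, we fix a model $\fX$ on which $\omega$ is represented by an ample line bundle $L$ on $\fX_s$, and on which $T_X$ extends to a vector bundle $\cT$.
We write $K$ for the class of $\det\cT^\vee$.

Classes of curves are $1$-cycles on $\fX_s$ modulo numerical equivalence, and \emph{degree} means $L$-degree.
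There are finitely many effective classes of bounded degree.
A \emph{rational curve} is a non-constant morphism $\bP^1\to X$; its class is the class of its reduction.
A \emph{rational class} is a non-empty sum of classes of rational curves.

\begin{lem}[Gromov compactness]\label{lem:compact}
Let $e>0$ and let $\fW\to\fX$ be a morphism of formal schemes of finite type.
There is $r>0$ with the following property.
Suppose that, over a finite extension of $k$, there exists modulo $r$ a one-pointed genus $0$ prestable map to $\fX$ of class $\beta$, with $0<L\cdot\beta\le e$, whose marked point lifts to $\fW$.
Then $\beta$ is a rational class, and some rational curve of degree at most $e$ meets the image of $\fW_\eta$.
\end{lem}
\begin{proof}
Formal stable maps of class $\beta$ form a formal stack $\overline{\mathcal M}_{0,1}(\fX,\beta)$ by \cite[\S8]{Yu}.
It is of finite type since $\fX_s$ is projective \cite{AO}.
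Choose a smooth affine atlas $\Spf A_\beta$ of $\overline{\mathcal M}_{0,1}(\fX,\beta)\times_\fX\fW$.
Only finitely many $\beta$ occur, so there is an integer $j$ such that $p^j$ kills each $A_\beta$ with $A_\beta[1/p]=0$.
Take $r>j$.

The stabilization \cite{BM} of the given map lifts to the atlas, since its base is artinian with algebraically closed residue field.
Hence $A_\beta[1/p]\ne0$.
A maximal ideal of this ring gives a formal stable map of class $\beta$ over a finite extension of $\kc$, with marked point in $\fW$.
The non-constant components of its generic fiber are the required curves.
\end{proof}

If $\fY$ is a model with quasi-projective special fiber, the Hilbert schemes of proper subschemes of the $\fY_{(r)}$, with a fixed Hilbert polynomial, form a formal scheme of finite type $\Hilb(\fY)$.
By the flattening theorem \cite[II, \S4]{BL}, its generic fiber parameterizes the proper flat families of closed subspaces of $\fY_\eta$ whose reductions have this polynomial.

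\begin{lem}\label{lem:locus}
The points of $X$ which lie on a rational curve of degree at most $e$ form a closed analytic subset $X_e$.
\end{lem}
\begin{proof}
The graphs of these curves form a Zariski open subset in finitely many proper spaces $\Hilb(\widehat\bP^1\times\fX)_\eta$.
Let $X_e$ be the image in $X$ of the universal family over the closure of this subset.
It is closed analytic by the proper mapping theorem.
By flatness, the union of the graphs is dense in the family.
So every point $x\in X_e$ is a limit of points lying on rational curves of degree at most $e$.
Now apply Lemma \ref{lem:compact} to the point $x\colon\Spf\kc\to\fX$.
\end{proof}

\section{Approximate curves and Frobenius covers}\label{sec:Frobenius}

A \emph{good curve} is a normal flat projective curve over $\kc$ with reduced special fiber.
It may be disconnected.
We identify it with its formal completion; recall that proper formal curves are algebraizable.

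\begin{lem}\label{lem:ci}
Let $\fZ$ and $L_1,\dots,L_m$ be as above, and let $\fZ^\circ\subset\fZ$ be a dense open subset.
For every $r$ there are a good curve $\fC$ and a morphism $u\colon\fC_{(r)}\to\fZ$ such that $u_*[\fC_s]$ is a positive multiple of $L_1\cdots L_m\cdot[\fZ_s]$.
Moreover $\fC_s$ has as many irreducible components as $\fZ_s$, and each of them meets $u^{-1}(\fZ^\circ)$.
\end{lem}
\begin{proof}
Replace the $L_i$ by very ample powers which extend to $\fZ_{(r)}$, together with all their sections.
By Bertini's theorem, general sections form a regular sequence on $\fZ_s$ and cut out a reduced curve $C_0$.
This curve has one irreducible component in each component of $\fZ_s$, and each of them meets $\fZ^\circ$.
Extensions of these sections cut out a flat lift $C_r\subset\fZ_{(r)}$.

Choose an affine open subset of $\fZ$ which contains the singular points of $C_0$ and trivializes the $L_i$.
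On it, we lift $C_r$ to a flat formal curve by lifting its equations.
The remaining points lie in a smooth affine open subset of $C_r$, which lifts as well.
The two lifts are smooth and affine on the overlap, so they can be glued compatibly with $C_r$.
Let $\fC$ be the normalization of the result.
Its special fiber is generically reduced and has no embedded points, so it is reduced.
\end{proof}

\begin{lem}\label{lem:polynomial}
Let $b_1,\dots,b_l\in\kc$ be distinct units, $q$ a power of $p$, $a$ an integer with $0<a<q$, and $r>0$.
For every sufficiently large power $N$ of $p$, there are $\phi\in\kc\{y\}$ and monic separable polynomials $R_i\in\kc[y]$ of degree $N/q$ such that
\[\phi\equiv y^N\ \text{modulo } r,\qquad R_i^a\ \text{divides}\ \phi-b_i\quad\text{for all } i.\]
\end{lem}
\begin{proof}
Let $S$ be a set of representatives of $\mu_N/\mu_q$, and put $R=\prod_{\zeta\in S}(y-\zeta)$.
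Divide: $y^N-1=AR^a+B$ with $\deg B<\deg R^a$.
We claim that all coefficients of $B$ have valuation at least $\val(N/q)/q$.

Let $\varrho=|1-\eta|<1$ for a primitive $q$-th root of unity $\eta$.
The closed discs of radius $\varrho$ around the points of $S$ are disjoint, and each contains exactly one coset of $\mu_q$.
At the Shilov point of any of these discs we therefore have
\[|R|^q=|y^N-1|=\varrho^q\prod_{\eta'\in\mu_N\setminus\mu_q}|1-\eta'|=\varrho^q\,|N/q|.\]
So $|(y^N-1)/R^a|=|y^N-1|^{1-a/q}\le|N/q|^{1/q}$ at this point.
The center $\zeta$ is the only possible pole of $(y^N-1)/R^a$ in the disc.
Hence the coefficients of its principal part at $\zeta$ have absolute value at most $|N/q|^{1/q}$.
Since $B/R^a$ is the sum of these principal parts, the claim follows.

Scaling $y$ by $N$-th roots of the $b_i$, we obtain $y^N-b_i=A_iR_i^a+B_i$, where $B_i\to0$ as $N\to\infty$.
For large $N$ and $i\ne j$, the element $A_iR_i^a-A_jR_j^a$ equals $b_j-b_i$ times a unit of $\kc\{y\}$.
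So $\delta_i=\prod_{j\ne i}(b_j-b_i)$ is congruent modulo $R_i^a$ to a multiple $e_i\in\kc\{y\}$ of $\prod_{j\ne i}R_j^a$.
Put $\phi=y^N-\sum_i e_iB_i/\delta_i$.
The $\delta_i$ do not depend on $N$, so $\phi$ has the required properties for large $N$.
\end{proof}

\begin{thm}\label{thm:Frobenius}
Let $\fC$ be a good curve and let $r,\epsilon>0$.
For every sufficiently large power $N$ of $p$, there are a good curve $\fC'$ and a morphism $F\colon\fC'_{(r)}\to\fC$ such that
\begin{enumerate}[(i)]
\item $F_s$ is finite, induces a bijection on irreducible components, and has degree $N$ on each of them;
\item $h^1(\cO_{\fC'_s})\le\epsilon N$.
\end{enumerate}
\end{thm}
\begin{proof}
By lifting a general pencil in a sufficiently ample linear system on $\fC_s$, we obtain a finite flat morphism $\pi\colon\fC\to\bP^1$ which is \'etale at the generic points of $\fC_s$.
Let $\delta$ be its degree.
Choose the coordinate so that $\pi$ is \'etale over the points $0$ and $\infty$ of the special fiber.
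Then the branch points $b_1,\dots,b_l$ of $\pi_\eta$ are units.
Choose a power $q>\delta!$ of $p$ with $l\,\delta\cdot\delta!/q\le\epsilon$, and let $a$ be the largest multiple of $\delta!$ which is less than $q$.
Take $\phi$ from Lemma \ref{lem:polynomial}.
It defines a finite flat endomorphism of the formal affine line $\widehat\bA^1$.

Over $\widehat\bA^1$, let $\fC'$ be the normalization of the pullback of $\fC$ by $\phi$.
Let $O\subset\widehat\bP^1$ be the preimage under $y^N$ of the open set over which $\pi$ is \'etale; it contains $\infty$.
Over $O$, let $\fC'$ be the pullback of $\fC$ by $y^N$.
On $O\cap\widehat\bA^1$ the two covers are finite \'etale and agree modulo $r$, so they are canonically isomorphic.
They glue to a normal finite cover $\fC'\to\widehat\bP^1$, and their projections to $\fC$ glue modulo $r$ to a morphism $F$.
The special fiber is generically \'etale over $\bP^1$, so it is reduced.
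Over $O$ it is the pullback of an \'etale cover by a purely inseparable map of degree $N$, which gives (i).

A branch point of $\fC'_\eta\to\bP^1$ is a zero of some $\phi-b_i$ in the closed unit disc.
If such a zero is not a zero of $(\phi-b_i)/R_i^a$, then $\phi$ has ramification index $a$ there.
All ramification indices of $\pi_\eta$ divide $a$, so by Abhyankar's lemma this zero is not a branch point.
Hence there are at most $l(N-aN/q)\le lN\delta!/q$ branch points.
By Riemann--Hurwitz, the genera of the components of $\fC'_\eta$ add up to at most $\epsilon N$.
This sum equals $h^1(\cO_{\fC'_s})$ because $\fC'_s$ is reduced.
\end{proof}

\section{Maps from curves with holes}\label{sec:holes}

Let $f$ be a morphism from a compact quasi-smooth curve to $X$.
Extend it to a semistable model of the source.
Each irreducible component $\Gamma$ of the special fiber defines a point of the analytic curve, and its smooth completion $\overline\Gamma$ maps to $\fX_s$.
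We define the \emph{class} and the \emph{area measure} of $f$ by
\[[f]=\sum_\Gamma f_*[\overline\Gamma],\qquad \mu_f=\sum_\Gamma\big(L\cdot f_*[\overline\Gamma]\big)\,\delta_\Gamma.\]
They do not depend on the model.
The masses of $\mu_f$ are non-negative integers.

\begin{defin}
A \emph{curve with discs} is the generic fiber $C$ of a connected good curve, together with the residue classes $\Delta_1,\dots,\Delta_h$ of $h\ge1$ distinct smooth points of the special fiber.
Each $\Delta_i$ is an open unit disc, and we fix a coordinate $z_i$ on it, with center $c_i$.
We denote by $\zeta_i$ the boundary point of $\Delta_i$, and call these points the \emph{vertices}.
Several discs may share a vertex $\zeta$; their number is denoted by $h_\zeta$.
The genus of $C$ is denoted by $g$.
\end{defin}

\begin{defin}
A \emph{map with holes} of depths $\lambda_1,\dots,\lambda_h>0$ is a morphism
\[f\colon C\setminus\bigcup_i\{\val z_i>\lambda_i\}\longrightarrow X.\]
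Put $T_i(f)=\int_{\Delta_i}\val(z_i)\,d\mu_f$.
We say that $f$ has \emph{margin} $\Lambda$ if $T_i(f)+\Lambda\le\lambda_i$ for all $i$.
\end{defin}

Since masses are integers, a map of margin $\Lambda$ has no area in $\{\val z_i>\lambda_i-\Lambda\}$.
In general, we say that a circle $\{\val z=\lambda\}$ is an \emph{$r$-neck} of $f$ if $f$ is defined and has no area on the annulus $\{|\val z-\lambda|<r\}$.

\begin{lem}\label{lem:neck}
\begin{enumerate}[(i)]
\item On an $r$-neck, $f$ is constant modulo $r$.
\item Suppose that $f$ is defined between two $r$-necks $\{\val z=\lambda\}$ and $\{\val z=\lambda'\}$, with $\lambda<\lambda'$.
Let $\beta$ be the part of $[f]$ lying between them.
Then there is modulo $r$ a one-pointed genus $0$ prestable map of class $\beta$, whose marked point is the value of $f$ on the second neck.
\end{enumerate}
\end{lem}
\begin{proof}
(i) As $L$ is ample, the reduction of $f$ is constant on the annulus around the neck.
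So $f$ maps this annulus into an affine chart of $\fX$.
Rescale $z$ to a coordinate $w$ which is a unit on the neck.
The coordinates of $f$ are Laurent series $\sum a_jw^j$ bounded by $1$, whence $\val a_j\ge|j|r$.

(ii) Take the smallest semistable model of $\bP^1$ whose vertices include the Shilov points of the two necks and the support of $\mu_f$ between them.
Removing the reductions of $0$ and $\infty$ gives a model of the closed annulus between the necks.
The map $f$ extends to this model, because it extends to a blow-up and contracts the exceptional curves.
Each neck is the generic fiber of an open subset $\Gm$, which lies in an open subset $\widehat\bA^1$ of the model of $\bP^1$.
By (i), we can extend $f$ modulo $r$ by a constant on each of the two copies of $\widehat\bA^1$.
\end{proof}

Now let $\gamma$ be a test class with $K\cdot\gamma<0$.
It is represented by an effective cycle on $\fX_s$, so $L\cdot\gamma>0$.
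Put
\[\tau=\frac{-K\cdot\gamma}{L\cdot\gamma}>0.\]

\begin{prop}\label{prop:start}
Let $e,\epsilon>0$ and let $\fZ^\circ\subset\fZ$ be a dense open subset.
There is $\alpha>0$ such that, for every $\Lambda>0$, there exist a curve with discs and a map with holes $f$ of depths $\lambda_i=\Lambda$ and degree $d>0$ with the following properties:
\begin{enumerate}[(i)]
\item $-K\cdot[f]\ge\tau d$, \ $g\le\epsilon d$, \ and \ $h\le(1+\epsilon)d/e$;
\item $\mu_f$ is supported on the vertices, so that $f$ has margin $\Lambda$;
\item $h_\zeta\ge\mu_f(\{\zeta\})/e$ and $h_\zeta\ge\alpha d$ for every vertex $\zeta$;
\item for each $i$ there is a point $y_i\in\fZ^\circ_\eta$ such that $f\equiv\nu(y_i)$ modulo $\lambda$ on every circle $\{\val z_i=\lambda\}$ with $0<\lambda\le\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1 (choose the constants).}
Let $\rho$ be the number of irreducible components of $\fZ_s$, and put $\alpha=\epsilon/(2\rho e)$.
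Choose $b>0$ such that $\cT|_{\fX_s}\otimes L^b$ is globally generated, and an integer $\kappa$ with $\kappa\ge be$ and $\kappa\alpha\ge2\epsilon$.

Let $\mathbb L$ be the cotangent complex of $\fX$ over $\kc$ \cite[\S7.2]{GR}, truncated to degrees $\ge-1$.
As $X$ is smooth, there is a morphism $\mathbb L\to\cT^\vee$ whose cone has torsion coherent cohomology.
Hence multiplication by some power $p^{c_0}$ on $\mathbb L$ factors through $\cT^\vee$.
Put $c=\kappa\Lambda+c_0$ and $r=3c$.

\smallskip
\emph{Step 2 (choose the curve).}
Apply Lemma \ref{lem:ci}, and then Theorem \ref{thm:Frobenius} with $N\ge1/\alpha$.
We obtain a morphism $f_0=\nu\circ u\circ F\colon\fC'_{(r)}\to\fX$ of positive degree, on which $K+\tau L$ has degree zero.
Replace $\fC'$ by a connected component on which $L$ has degree $d>0$ and $K+\tau L$ has degree $\le0$.
Then $d\ge N$, so the genus is $g\le\epsilon d$.

The special fiber has at most $\rho$ irreducible components.
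On a component $\zeta$ of degree $d_\zeta$, choose $h_\zeta=\lceil d_\zeta/e+\alpha d\rceil$ smooth points which map to the smooth locus of $\fZ^\circ$.
Call all these points $p_1,\dots,p_h$, and let $\Delta_i$ be their residue classes.
We have $h\le d/e+\rho\alpha d+\rho\le(1+\epsilon)d/e$.

\smallskip
\emph{Step 3 (bound the obstructions).}
The line bundle $A=f_0^*L^{-b}(\kappa\sum p_i)$ on $\fC'_s$ has degree at least $2g$ on each component.
It follows that $H^1(A)=0$.
Indeed, a non-zero map from $A$ to the dualizing sheaf would give a generic isomorphism $A|_B\to\omega_B$ on some subcurve $B$.
This would force $\deg A|_B\le-2\chi(\cO_B)\le2g-2$.
Since $f_0^*\cT(\kappa\sum p_i)$ is a quotient of a sum of copies of $A$, its $H^1$ vanishes too.

Blow up $\fC'$ at each $p_i$ along the ideal generated by $z_i$ and an element of valuation $\Lambda$.
Remove the reductions of the centers $c_i$, and call the result $\fS$.
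It is a model of $C\setminus\bigcup\{\val z_i>\Lambda\}$.
Its special fiber is $\fC'_s$ with an affine line attached at each $p_i$.
The exceptional Cartier divisor $G$ restricts to $\sum p_i$ on $\fC'_s$.
So $H^1(\fS_s,f_0^*\cT(\kappa G))=0$.

Let $f_1\colon\fS_{(r')}\to\fX$ be any morphism which agrees with $f_0$ on $\fS_s$.
By d\'evissage, $H^1(\fS_{(r')},f_1^*\cT(\kappa G))=0$.
Multiplication by an element of valuation $\kappa\Lambda$ on $\cO_\fS$ factors through $\cO(\kappa G)$, so it kills $H^1(\fS_{(r')},f_1^*\cT)$.
By Step 1,
\begin{equation}\label{eq:ext}
\Ext^1\big(Lf_1^*\mathbb L,\cO_{\fS_{(r')}}\big)\ \text{is killed by elements of valuation } c.
\end{equation}

\smallskip
\emph{Step 4 (iterate).}
Let $f_1$ be such a morphism modulo some $r_1>2c$.
By \cite{Ill}, the obstruction to extending it modulo $2r_1-c$ lies in the group \eqref{eq:ext} for $r'=r_1-c$.
The obstruction to extending its restriction from precision $r_1-c$ to precision $2r_1-2c$ lies in the same group.
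By functoriality, the second obstruction is the first one multiplied by an element of valuation $c$, so it is zero.
We thus obtain a morphism modulo $2r_1-2c$ which agrees with $f_1$ modulo $r_1-c$.

Starting from $f_0$, this process converges to a morphism $f\colon\fS\to\fX$ with $f\equiv f_0$ modulo $2c$.
Its reduction is that of $f_0$, which gives (i)--(iii).
For (iv), let $y_i$ be a lift of $uF(c_i)$, and note that $f_0$ is given on $\Delta_i$ by power series in $z_i$ with integral coefficients.
\end{proof}

\section{Bending maps with holes}\label{sec:bend}

By a piecewise linear function on $C$ we mean a piecewise affine function on a finite skeleton, composed with the retraction.
Its Laplacian $\ddc\psi$ is the measure whose mass at a point is the sum of the outgoing slopes.
Every finitely supported measure of total mass zero on a skeleton is a Laplacian, and $\int\psi\,\ddc\psi'=\int\psi'\,\ddc\psi$.

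\begin{thm}\label{thm:bend}
There is a constant $c_*$, depending only on $\fX$ and $\cT$, with the following property.
Let $t>c_*$, and let $f$ be a map with holes of depths $\lambda_i$ and margin $4t$ such that
\begin{equation}\label{eq:dimension}
-K\cdot[f]+n(1-g)\ge(n+1)h.
\end{equation}
Then there are a map with holes $f'$ on the same curve with discs, of depths $\lambda_i'=\lambda_i-2t$, and a piecewise linear function $\psi$, such that
\begin{enumerate}[(i)]
\item $[f']=[f]$ and $\ddc\psi=\mu_{f'}-\mu_f$;
\item $T_i(f')=T_i(f)+\psi(\zeta_i)$ for all $i$, and $\max_i\psi(\zeta_i)=t$;
\item $f'\equiv f$ modulo $t/2$ on each circle $\{\val z_i=\lambda'_i-t/2\}$.
\end{enumerate}
In particular, $f'$ has margin $t$.
\end{thm}

In \eqref{eq:dimension}, $nh$ parameters are spent on fixing the map at the holes.
Another $h-1$ parameters prevent the deformation from concentrating at a single hole, and one is left for moving.

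Fix a finite covering of $\fX$ by affine open subsets on which $\cT$ is trivialized, each with a closed embedding into a formal affine space.

\begin{lem}\label{lem:glue}
There is a constant $c_*$ with the following property.
Let $\fU$ be one of these open subsets, and let $f\colon\Gm\to\fU$ be congruent modulo $r>c_*$ to a point $x\in\fU(\kc)$.
Then there is an automorphism $\theta$ of $\Gm\times\fU$ over $\Gm$ which sends the constant section $x$ to $f$.
Moreover $\theta$ and its relative differential, written in the frame of $\cT$, are congruent to the identity modulo $r-c_*$.
\end{lem}
\begin{proof}
The smooth affinoid $U=\fU_\eta$ is a retract of a tubular neighborhood in the ambient polydisc \cite{Kie,Elk}.
Let $\Pi$ be the retraction.
Then $\Pi(u+v)$ is a convergent power series in $v$, with coefficients in $\cO(U)$ and constant term $u$.
So there is $c_*$ such that, for $\val v\ge r>c_*$, the map $u\mapsto\Pi(u+v)$ and its differential are integral and congruent to the identity modulo $r-c_*$.
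Put $\theta(w,u)=\big(w,\Pi(u+f(w)-x)\big)$.
It is an automorphism because it is the identity on the special fiber.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bend}]
\emph{Step 1 (reglue the target).}
Let $D_i$ be the closed disc $\{\val z_i\ge\lambda'_i\}$, with Shilov point $\xi_i$.
Choose a strictly semistable model $\fC$ of $C$ which has components corresponding to all $\zeta_i$ and $\xi_i$, and no other component inside the $\Delta_i$.
Then $D_i$ is the generic fiber of an open subset $\fD_i\simeq\widehat\bA^1$ of $\fC$, whose origin $\bar c_i$ is the reduction of $c_i$.

The circle $\{\val z_i=\lambda_i'\}$ is a $2t$-neck of $f$.
By Lemma \ref{lem:neck}, $f$ is congruent on it, modulo $2t$, to one of its values $x_i$.
Let $\fU_i$ be a chart containing $x_i$, and let $\theta_i$ be given by Lemma \ref{lem:glue}.
Define $\fY\to\fC$ by gluing each $\fD_i\times\fU_i$ to $(\fC\setminus\{\bar c_1,\dots,\bar c_h\})\times\fX$ along $(\fD_i\setminus\bar c_i)\times\fU_i$ by means of $\theta_i$.
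Since the $\theta_i$ reduce to the identity, $\fY_s$ is an open subscheme of $\fC_s\times\fX_s$.
Put $Y=\fY_\eta$.

In this proof, a \emph{section} means a section $\sigma$ of $Y\to C$ with $\sigma(c_i)=x_i$ for all $i$.
Using the projection $\fY_s\to\fX_s$, we define its class $[\sigma]$ and its area measure $\mu_\sigma$ on $C$ as before.
The map $f$ and the constants $x_i$ glue to a section $\sigma_0$, with $[\sigma_0]=[f]$ and $\mu_{\sigma_0}=\mu_f$.
The pullbacks of $\cT$ glue to a model of $T_{Y/C}$ whose special fiber is pulled back from $\fX_s$.
So $\deg\sigma_0^*T_{Y/C}=-K\cdot[f]$.

\smallskip
\emph{Step 2 (choose a family).}
Let $H\subset\Hilb(\fY)_\eta$ be the closed subspace of the curves which contain all the points $(c_i,x_i)$, for the Hilbert polynomial of $\sigma_0$.
The sections form a Zariski open subset of $H$.
By deformation theory and \eqref{eq:dimension},
\[\dim_{\sigma_0}H\ge\chi\Big(\sigma_0^*T_{Y/C}\big(-\textstyle\sum c_i\big)\Big)=-K\cdot[f]+n(1-g)-nh\ge h.\]
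Let $M$ be the normalization of an irreducible component of $H$ through $\sigma_0$ of dimension at least $h$, and lift $\sigma_0$ to $M$.
Choose a normal model $\fM$ of $M$ which is projective over $\Hilb(\fY)$, and let $\pi\colon\fG\to\fM$ be the universal family.
Every non-empty strictly analytic domain in $M$ contains sections.
All sections in $M$ have class $[f]$, since $\pi$ is flat and $\fM$ is connected.

Let $z\in C(k)$ reduce to $\bar c_1$.
For every section, $\sigma(z)$ lies in the chart $\fU_1$.
Its coordinates are analytic functions of $\sigma$ bounded by $1$, so they extend to $M$ by the Riemann extension theorem \cite{Lut}.
As $z$ varies, their differentials span the cotangent space of $H$ at every section, because a global section of $\sigma^*T_{Y/C}$ with infinitely many zeros vanishes.
Hence $h$ of these functions define a generically quasi-smooth morphism
\[\mathrm{ev}\colon M\longrightarrow\bA^h.\]

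\smallskip
\emph{Step 3 (integrate against the area).}
For a vertical $\Q$-Cartier divisor $G$ on a model, let $\varphi_G$ be the function on the generic fiber given by the valuation of a local equation.
We claim that for every such $G$ on $\fC$, there is a vertical $\Q$-Cartier divisor $\langle G\rangle$ on $\fM$ such that
\begin{equation}\label{eq:Div}
\varphi_{\langle G\rangle}(\sigma)=\int\varphi_G\,d\mu_\sigma,\qquad
\langle G\rangle\cdot B=\big(L\cdot\cO(G)\cdot[\fG_B]\big)
\end{equation}
for every section $\sigma\in M$ and every smooth proper curve $B\to\fM_s$.

By linearity we may assume that $G$ is effective and Cartier.
Its pullback to $\fG$, again denoted by $G$, is a Cartier divisor contained in some $\fG_{(r)}$.
So a power $L^l$ extends to a line bundle $\mathcal L$ on $\fG_{(r)}$, which we restrict to $G$.
The complexes $R\pi_*(\mathcal L|_G)$ and $R\pi_*\cO_G$ are perfect, and acyclic on the generic fiber.
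Using the divisor of Knudsen and Mumford \cite{KM}, put
\[\langle G\rangle=\tfrac1l\big(\Div R\pi_*(\mathcal L|_G)-\Div R\pi_*\cO_G\big).\]
Its formation commutes with pullback to a point $\sigma\colon\Spf\kc\to\fM$.
There it has multiplicity $\frac1l(\chi(\mathcal L|_G)-\chi(\cO_G))$, which is the degree of $L$ on the cycle $G\cap\fG_\sigma$.
The projection formula on a semistable model of $\sigma$ gives the first equality.

The derived restriction of $\cO_G$ to the surface $\fG_B$ is the complex $[\cO(-G)\to\cO]$.
That of $\mathcal L|_G$ has the same cohomology sheaves, twisted by $L^l$.
The degree of a perfect complex of rank zero on $B$ is its Euler characteristic.
Hence, computing on $\fG_B$,
\[l\,\langle G\rangle\cdot B=\chi(L^l)-\chi(L^l(-G))-\chi(\cO)+\chi(\cO(-G)),\]
which gives the second equality.

\smallskip
\emph{Step 4 (balance the holes).}
Let $v_i$ be the function equal to $\min(\val z_i,\lambda'_i)$ on $\Delta_i$ and to $0$ elsewhere.
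Then $\ddc v_i=\delta_{\zeta_i}-\delta_{\xi_i}$.
For $1\le j<h$, choose $u_j$ with $\ddc u_j=\delta_{\xi_j}-\delta_{\xi_h}$ and $u_j(\xi_h)=0$.
All these functions are of the form $\varphi_G$.
Put
\[\eta_j(\sigma)=\int u_j\,d(\mu_\sigma-\mu_f),\qquad
\Theta(\sigma)=\max_i\int v_i\,d(\mu_\sigma-\mu_f).\]
By Step 3, after a normalized admissible blow-up of $\fM$, they extend to functions on $M$ given by vertical $\Q$-Cartier divisors.
We may also assume that $\eta_j$ is given by $E_j^+-E_j^-$, where $E_j^\pm$ are effective with disjoint supports.
We claim:
\begin{equation}\label{eq:claim}
\text{there is a section $\sigma\in M$ with $\eta_1(\sigma)=\dots=\eta_{h-1}(\sigma)=0$ and $\Theta(\sigma)=t$.}
\end{equation}
Suppose not.
These equations define a strictly analytic domain, which must then be empty.
Let $\fW$ be the connected component of $\fM\setminus\bigcup_jE_j^\pm$ whose generic fiber $W$ contains $\sigma_0$.
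By normality $W$ is connected.
As $\Theta(\sigma_0)=0$, we have $\Theta<t$ on $W$.
Let $\mathcal V$ be the set of irreducible components of $\fM_s$, with their reduced structure, which meet $\fW$.
Steps 5 and 6 will contradict each other.

\smallskip
\emph{Step 5 (few functions).}
We show that $\cO(V\cap\fW)$ has transcendence degree at most $h-1$ over $\tilde k$ for every $V\in\mathcal V$.

A section $\sigma$ with $\Theta(\sigma)\le t$ satisfies
\begin{equation}\label{eq:nomass}
\int v_i\,d\mu_\sigma\le T_i(f)+t\le\lambda_i'-t .
\end{equation}
So it has no area in $D_i$, and its reduction over $\fD_i$ is the constant $\bar x_i$.
Therefore the special fiber of its closure is supported in the closed set
\[P=(\fC_s\times\fX_s)\setminus\bigcup_i\fD_{i,s}\times(\fX_s\setminus\bar x_i).\]
This set is projective and contained in $\fY_s$.
Hence the subschemes supported in $P$ form a projective closed subset of $\Hilb(\fY)_s$.
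Every closed point of $V\cap\fW$ is the reduction of a section in $W$, so $V$ maps into this closed subset.
In particular $V$ is projective.

Let $B\to V$ be a smooth proper curve, and write $u_j=\varphi_G$.
On $\fC_s$, the bundle $\cO(G)$ is numerically equivalent to $\bar c_j-\bar c_h$.
The part of $\fG_B$ lying over any $\bar c_i$ maps to a single point of $\fX_s$.
So $L\cdot\cO(G)\cdot[\fG_B]=0$.
By \eqref{eq:Div}, $E_j^+$ and $E_j^-$ are numerically equivalent on $V$.

They are also effective and disjoint on $V$.
So they are nef, and their squares are numerically trivial.
It follows that $E=\sum_j(E_j^++E_j^-)|_V$ is nef of numerical dimension at most $h-1$.
Its Iitaka dimension is then at most $h-1$.
Since $V\cap\fW$ is the complement of $E$, the assertion follows.

\smallskip
\emph{Step 6 (many functions).}
Each $V\in\mathcal V$ defines a point $w_V\in W$ which reduces to its generic point.
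The supremum norm on $W$ is the maximum over these points, and the functions of norm at most $1$ are the sections of $\cO_\fW$.
The residue field of $w_V$ is $\tilde k(V)$, of transcendence degree $\dim M$.
So $w_V$ lies in no proper closed analytic subset, and the fiber of $\mathrm{ev}$ has dimension $\dim M-h$ at $w_V$.
By Abhyankar's inequality, the residue field of $\mathrm{ev}(w_V)$ has transcendence degree $h$.

Among the points $\mathrm{ev}(w_V)$, choose a minimal subset $S$ which computes the supremum norm on $W$ of every polynomial on $\bA^h$.
Pick $y=\mathrm{ev}(w_V)\in S$.
All absolute values at these points lie in $|k^\times|^{\Q}\cup\{0\}$.
By minimality, after taking a power and scaling, we find a polynomial $Q_0$ with $|Q_0(y)|=1$ and $|Q_0|<1$ on $S\setminus\{y\}$.
If $Q$ is any polynomial with $|Q(y)|=1$, then $Q_0^jQ$ has norm $1$ on $W$ for large $j$.
It therefore reduces to a non-zero regular function on $V\cap\fW$.

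Every non-zero element of the residue field of $y$ has a power which is the ratio of the reductions of two such polynomials $Q$.
So $\cO(V\cap\fW)$ has transcendence degree at least $h$.
This contradicts Step 5, and proves \eqref{eq:claim}.

\smallskip
\emph{Step 7 (conclude).}
Take $\sigma$ as in \eqref{eq:claim}.
By \eqref{eq:nomass} it has no area in the $D_i$.
Its restriction to $C\setminus\bigcup\{\val z_i>\lambda'_i\}$ is a map $f'$ to $X$, with $\mu_{f'}=\mu_\sigma$ and $[f']=[f]$.
Let $\psi$ solve $\ddc\psi=\mu_{f'}-\mu_f$ with $\psi(\xi_h)=0$.
By symmetry of the Laplacian, $\psi(\xi_j)=\eta_j(\sigma)=0$, and
\[T_i(f')-T_i(f)=\int v_i\,\ddc\psi=\psi(\zeta_i)-\psi(\xi_i)=\psi(\zeta_i).\]
This gives (i) and (ii).

On the annulus $\{\lambda_i'-t<\val z_i\le\lambda_i'\}$, both $f$ and $f'$ take values in the residue class of $x_i$.
So their coordinates are Laurent series bounded by $1$.
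On the circle $\{\val z_i=\lambda'_i\}$, each of them is the composite of $\theta_i$ with a map $\fD_i\to\fU_i$ sending $c_i$ to $x_i$.
Hence their constant terms are congruent to $x_i$ modulo $2t-c_*>t$.
On the circle $\{\val z_i=\lambda_i'-t/2\}$, the other terms have valuation at least $t/2$.
This gives (iii).
\end{proof}

\section{Bend-and-break and the cone theorem}\label{sec:break}

We first show that a disc with bounded area and large $T_i$ contains a bubble.

\begin{lem}\label{lem:cut}
Let $E\ge1$ and $\Lambda>0$.
The following holds for all $t$ which are sufficiently large in terms of $E$ and $\Lambda$.
Let $f'$ be a map with holes of depths $\lambda_i'$ and margin $t$, and let $i$ be an index with $T_i(f')\ge t$ and $\mu_{f'}(\Delta_i)\le E$.
Then there is $\lambda<\lambda_i'-t/2$ such that
\begin{enumerate}[(i)]
\item the circles $\{\val z_i=\lambda\}$ and $\{\val z_i=\lambda'_i-t/2\}$ are $\Lambda$-necks, and $f'$ has positive area between them;
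\item the restriction $f''$ of $f'$ obtained by decreasing the $i$-th depth to $\lambda$ satisfies $T_i(f'')+\Lambda\le\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $a_1<\dots<a_l$ be the values of $\val z_i$ on the support of $\mu_{f'}$ in $\Delta_i$, and put $a_0=0$.
We have $l\le E$ and $t/E\le a_l\le\lambda_i'-t$.
If $a_{j+1}<Ea_j+2\Lambda$ for all $j<l$, then $a_l$ is bounded in terms of $E$ and $\Lambda$.
So for large $t$ there is $j<l$ with $a_{j+1}\ge Ea_j+2\Lambda$.
Take $\lambda=Ea_j+\Lambda$.
Then (i) holds once $t\ge2\Lambda$, and (ii) holds because $T_i(f'')\le Ea_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $e_0=(n+1)/\tau$, and choose $e>e_0$ with the same integer part.
Degrees are integers, so $X_e=X_{e_0}$, and we must show that $\nu(Z)\subset X_e$.
Suppose not.
By Lemma \ref{lem:locus}, $\nu^{-1}(X_e)$ is then a closed analytic subset of $Z$ of smaller dimension.
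So there is a dense open subset $\fZ^\circ\subset\fZ$ such that $\nu(\fZ_\eta^\circ)$ does not meet $X_e$.
Let $\Lambda$ be the precision given by Lemma \ref{lem:compact} for $e$ and $\fZ^\circ\to\fX$.

Choose $\epsilon>0$ with $\tau-n\epsilon\ge(n+1)(1+\epsilon)/e$, and let $t$ be large.
Proposition \ref{prop:start} gives a map with holes $f$ of margin $4t$ which satisfies \eqref{eq:dimension}.
Take $f'$ and $\psi$ from Theorem \ref{thm:bend}, and let $\zeta$ be a vertex with $\psi(\zeta)=t$.

Since $\mu_f$ is supported on the vertices, $\ddc\psi\ge0$ away from them.
By the maximum principle on a finite graph, $\psi$ attains its global maximum at $\zeta$.
So all outgoing slopes of $\psi$ at $\zeta$ are $\le0$.
Their sum is $\mu_{f'}(\{\zeta\})-\mu_f(\{\zeta\})$, and the slope into a disc $\Delta_i$ is $-\mu_{f'}(\Delta_i)$.
Therefore
\[\sum_{i\colon\zeta_i=\zeta}\mu_{f'}(\Delta_i)\le\mu_f(\{\zeta\})\le e\,h_\zeta .\]
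Hence some disc at $\zeta$ has $\mu_{f'}(\Delta_i)\le e$.
It also has $T_i(f')=t$; in particular $e\ge1$.

Lemmas \ref{lem:cut} and \ref{lem:neck} now give a genus $0$ prestable map modulo $\Lambda$ of positive degree at most $e$.
By Theorem \ref{thm:bend}(iii) and Proposition \ref{prop:start}(iv), its marked point is $\nu(y_i)$ with $y_i\in\fZ^\circ_\eta$.
By Lemma \ref{lem:compact}, a rational curve of degree at most $e$ meets $\nu(\fZ_\eta^\circ)$.
This is a contradiction.
\end{proof}

\begin{lem}\label{lem:short}
Every rational class is a sum of classes of rational curves $R$ with $-K\cdot R\le n+1$.
\end{lem}
\begin{proof}
Let $f\colon\bP^1\to X$ satisfy $-K\cdot[f]\ge n+2$.
By induction on the degree, it suffices to write $[f]$ as a sum of two rational classes.
Let $E$ be its degree, and let $r$ be given by Lemma \ref{lem:compact} for $E$ and $\fW=\fX$.

Take the discs $\Delta_1=\{|z|<1\}$ and $\Delta_2=\{|z|>1\}$, which share their vertex.
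By restriction, $f$ defines maps with holes of class $[f]$ and of arbitrarily large margin.
They satisfy \eqref{eq:dimension} with $g=0$ and $h=2$.
Theorem \ref{thm:bend} gives $f'$ with $T_1(f'),T_2(f')\ge t$.
Apply Lemma \ref{lem:cut} with $\Lambda=2r$ to both discs.
We obtain $[f]=\beta_1+\beta_2+[f'']$, where $\beta_1,\beta_2\ne0$ and $f''$ has margin $2r$.
Each of the three classes lies between two $r$-necks on an annulus.
By Lemmas \ref{lem:neck} and \ref{lem:compact}, $\beta_1$ and $\beta_2$ are rational classes, and $[f'']$ is rational or zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $0<\tau'<\tau$.
Choose $e$ large and $\epsilon$ small, so that
\[(n+1)(1+\epsilon)/e+n\epsilon\le\tau-\tau'.\]
Take $\alpha$ from Proposition \ref{prop:start} with $\fZ^\circ=\fZ$, and put $E=\lceil2/\alpha\rceil$.
Let $\Lambda_0$ be given by Lemma \ref{lem:compact} for $E$ and $\fW=\fX$.
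Inductively, choose $t_j>\max(\Lambda_j,c_*)$ large enough for Lemma \ref{lem:cut} with $E$ and $\Lambda_j$, and put $\Lambda_{j+1}=4t_j$.
Let $f$ be given by Proposition \ref{prop:start} with margin $\Lambda_{E+1}$, and let $d$ be its degree.

Suppose that $f_1$ is a map with holes on the same curve with discs, which has degree at most $d$, has margin $\Lambda_{j+1}$, and satisfies \eqref{eq:dimension}.
Theorem \ref{thm:bend} gives a map $f_1'$ and a vertex $\zeta$ such that $T_i(f_1')\ge t_j$ for all discs at $\zeta$.
We have $h_\zeta\ge\alpha d\ge2d/E$, and at most $d/E$ discs have area greater than $E$.
So Lemma \ref{lem:cut} applies to at least $d/E$ discs.
Applying it to all of them, we obtain a map with holes $f_2$ of margin $\Lambda_j$.
By Lemmas \ref{lem:neck} and \ref{lem:compact}, $[f_1]-[f_2]$ is a rational class of degree at least $d/E$.

We start from $f$ and repeat this operation as long as \eqref{eq:dimension} holds.
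The margin allows $E+1$ repetitions, while the degree allows at most $E$.
So we reach a map $f_\infty$ for which \eqref{eq:dimension} fails.
Then
\[-K\cdot[f_\infty]<(n+1)h+ng\le(\tau-\tau')d .\]
Hence $\beta=[f]-[f_\infty]$ is a rational class with $-K\cdot\beta>\tau'd\ge\tau'\,L\cdot\beta$.
By Lemma \ref{lem:short}, there is a rational curve $R$ with
\[\tau'\,L\cdot R<-K\cdot R\le n+1 .\]
For $\tau'\ge\tau/2$ these curves have bounded degree, so they fall into finitely many classes.
Letting $\tau'\to\tau$, we find one with $-K\cdot R\ge\tau\,L\cdot R$.
This is the first assertion.

Finally, suppose that $K_X$ is not nef.
The least $t$ for which $K_X+t\omega$ is nef is the supremum of $-K_X\cdot\gamma/\omega\cdot\gamma$ over the test classes with $K_X\cdot\gamma<0$.
Rational curves define test classes.
So by the first assertion, it suffices to take the supremum over rational curves with $0<-K_X\cdot R\le n+1$.
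Only finitely many classes of such curves have ratio above any given positive number, so the supremum is attained.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001).

\bibitem{BPR} M.~Baker, S.~Payne and J.~Rabinoff, \emph{On the structure of non-archimedean analytic curves}, Contemp. Math. 605 (2013).

\bibitem{BM} K.~Behrend and Yu.~Manin, \emph{Stacks of stable maps and Gromov--Witten invariants}, Duke Math. J. 85 (1996).

\bibitem{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Formal and rigid geometry I, II}, Math. Ann. 295 and 296 (1993).

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. 119 (1995).

\bibitem{CH} J.~Cao and A.~H\"oring, \emph{Rational curves on compact K\"ahler manifolds}, arXiv:1502.03936.

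\bibitem{Con} B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem{DP} J.-P.~Demailly and M.~P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem{Jets} B.~Dong, G.~Gao, B.~Guo, Z.~Sun, B.~Wu and S.-Y.~Xie, \emph{Constructing rational curves via jets on projective varieties with non-nef canonical bundle}, arXiv:2609.28465.

\bibitem{Elk} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem{GR} O.~Gabber and L.~Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{HP} C.~Hacon and M.~P\u aun, \emph{On the canonical bundle formula and adjunction for generalized K\"ahler pairs}, arXiv:2404.12007.

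\bibitem{HL} D.~Hansen and S.~Li, \emph{Line bundles on rigid varieties and Hodge symmetry}, Math. Z. 296 (2020).

\bibitem{Ill} L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem{JLR} E.~Jovinelly, B.~Lehmann and E.~Riedl, \emph{Optimal bounds in Bend-and-Break}, preprint, 2025.

\bibitem{Kie} R.~Kiehl, \emph{Die de Rham Kohomologie algebraischer Mannigfaltigkeiten \"uber einem bewerteten K\"orper}, Publ. Math. IH\'ES 33 (1967).

\bibitem{KM} F.~Knudsen and D.~Mumford, \emph{The projectivity of the moduli space of stable curves I. Preliminaries on ``det'' and ``Div''}, Math. Scand. 39 (1976).

\bibitem{KT} M.~Kontsevich and Yu.~Tschinkel, \emph{Non-archimedean K\"ahler geometry}, unpublished note, 2002.

\bibitem{Li} S.~Li, \emph{On rigid varieties with projective reduction}, J. Algebraic Geom. 29 (2020).

\bibitem{LSWZ} Y.~Li, H.~Sun, Z.~Wang and X.~Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.

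\bibitem{Lut} W.~L\"utkebohmert, \emph{Der Satz von Remmert--Stein in der nichtarchimedischen Funktionentheorie}, Math. Z. 139 (1974).

\bibitem{MM} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem{Mori79} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).

\bibitem{Mori82} S.~Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. 116 (1982).

\bibitem{Ou} W.~Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem{Pet} A.~Petrov, \emph{Rigid-analytic varieties with projective reduction violating Hodge symmetry}, Compos. Math. 157 (2021).

\bibitem{Sch} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem{Yu} T.~Y.~Yu, \emph{Gromov compactness in non-archimedean analytic geometry}, arXiv:1401.6452.

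\end{thebibliography}
\end{document}
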